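\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\Ks}{K^{\mathrm s}}
\newcommand{\Kb}{\bar K}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\GL}{\operatorname{GL}}
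\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

\title[Points of low degree on hyperelliptic curves in characteristic $2$]{Pencils of quadrics in characteristic
\texorpdfstring{$2$}{2} and points of low degree on hyperelliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ be any power of $2$ and fix $g\geq3$. We prove that $100\%$ of the hyperelliptic curves of genus $g$ over
$\F_q(t)$, ordered by height, have no closed point of degree less than $g/2$ other than fibres of the hyperelliptic map,
and we bound the exceptional set with a power saving. Thus almost all of these curves have no unexpected quadratic point
if $g\geq5$, and no cubic point if $g\geq7$. We attach to a point a pencil of quadrics, defined by residues, whose size
is controlled by the height of the curve alone, and show that the pencils coming from points of degree less than $g/2$
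satisfy an algebraic differential equation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:intro}

Let $C$ be a hyperelliptic curve of genus $g$ over a global field $K$, with double cover $x\colon C\to\PP^1$. The fibres
of $x$ supply infinitely many closed points of every even degree. Following Gunther and Morrow \cite{GM}, we call a closed
point $P$ \emph{unexpected} if $K(P)=K(x(P))$; every point of odd degree is unexpected. For $k<g$ the $k$-th symmetric
power of $C$ is of general type, and one expects that $100\%$ of the curves of genus $g$ have no unexpected point of degree
$k$. For odd $k$ and locally soluble curves over $\Q$ this is contained in a conjecture of Bhargava recorded in
\cite{BeG}.

The results in the literature concern positive proportions, or limits as $g\to\infty$. Over $\Q$, Bhargava \cite{Bh}
proved that the proportion of curves without a rational point tends to $1$ with $g$. Poonen and Stoll \cite{PS} proved
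the analogue for curves with a marked Weierstrass point, using the Selmer averages of Bhargava and Gross \cite{BG}.
Bhargava, Gross and Wang \cite{BGW} showed that a positive proportion of locally soluble curves have no point of odd
degree, and that for fixed odd $k$ the proportion without a point of degree $k$ tends to $1$ with $g$. In even degree
less is known. For curves with a marked Weierstrass point, Gunther and Morrow \cite{GM} gave conditional bounds for the
number of unexpected points on a positive proportion of curves, and Laga and Swaminathan \cite{LS} proved that a positive
proportion have no unexpected quadratic point when $g\geq4$. Averages of $2$-Selmer groups have also been studied over
function fields \cite{HLN,Da,BSW}, and by Achenjang \cite{Ac} for elliptic curves in characteristic $2$.

These arguments lose a positive proportion of the curves of a given genus, because they test Selmer elements in the
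groups $J(K_v)/2J(K_v)$, with $J$ the Jacobian, and away from characteristic $2$ these groups are finite. In
characteristic $2$ they are infinite, and there is room for the points of low degree to occupy a set of measure zero. In
this article we use that room to prove a density-one theorem in fixed genus, for points of odd and of even degree.

\subsection{Setting and main result}
Let $q$ be a power of $2$, $K=\F_q(t)$ and $g\geq3$, and put $m=g+1$ and $n=2m$. For $d\geq1$ let $\cF_d$ be the set of
pairs $(h,f)\in\F_q[t,x]^2$ with
\[
\deg_xh\leq m,\qquad\deg_xf\leq 2m,\qquad\deg_th\leq d,\qquad\deg_tf\leq2d .
\]
Such a pair defines the double cover
\begin{equation}\label{eq:C}
C\colon\ y^2+h(x)\,y=f(x)
\end{equation}
of $\PP^1_K$, completed in the weighted projective plane $\PP(1,1,m)$. Every smooth curve of genus $g$ with a map of
degree $2$ to $\PP^1_K$ arises in this way for some $d$.

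\begin{theorem}\label{thm:main}
There is $\delta=\delta(g)>0$ such that, for all but $O_{q,g}\bigl(q^{-\delta d}\,|\cF_d|\bigr)$ of the pairs
$(h,f)\in\cF_d$, the curve \eqref{eq:C} is smooth of genus $g$ and has no unexpected closed point of degree less than
$g/2$.
\end{theorem}

The constant field is arbitrary, so $q=2$ is allowed. No bound is imposed on the height of the point, and its residue
field may be inseparable over $K$. A point over an extension of odd degree gives a closed point of odd degree, and a
closed point which is not unexpected is a fibre of $x$. Hence:

\begin{corollary}\label{cor:main}
Fix $k\geq1$ and $g>2k$. For $100\%$ of the hyperelliptic curves of genus $g$ over $K$, ordered by height, the following
holds.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $k$ is odd, the curve has no point over any extension of $K$ of degree $k$.
\item If $k$ is even, every effective divisor of degree $k$ on the curve is a pull-back from $\PP^1_K$.
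\end{enumerate}
\end{corollary}

This settles the density-one problem over $K$ for each degree $k$ in all but finitely many genera. It does not cover the
whole expected range: we prove nothing for $g/2\leq k<g$.

\subsection{The idea of the proof}
An unexpected point of degree $k$ is given by equations $u(x)=0$, $y=v(x)$ with $\deg u=k$, and so by a factorisation
$f+v^2+hv=uw$. On the $n$-dimensional $K$-vector space $M=(K[x]/(h))^2$ put
\begin{equation}\label{eq:pencil}
\bq(y_1,y_2)=u\,y_1^2+h\,y_1y_2+w\,y_2^2\in K[x]/(h^2),\qquad Q_i=\Res\bigl(x^i\,\bq/h^2\bigr)\quad(i\geq0),
\end{equation}
where $\Res$ is the coefficient of $x^{-1}$ in the expansion at $x=\infty$. We call $Q=(Q_0,Q_1)$ the \emph{pencil} of
the triple $(u,h,w)$. However large the point is, $M$ has a basis in which the size of $Q$ is controlled by $d$, and the
number of pencils of this size is about the number of curves. That alone gives no saving. The saving comes from the
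derivation $\partial=d/dt$. Let $\cV$ be the affine space of pairs of quadratic forms in $n$ variables.

\begin{theorem}\label{thm:ode}
Let $1\leq k<g/2$. There is a Zariski closed subset $Z\subset(\cV\times\cV)(\Kb)$ with the following properties.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $Q\in\cV(K)$ is isomorphic to the pencil of a triple $(u,h,w)$ with $\deg u=k$, $\deg h=m$ and
$\deg w\leq2m-k$, then $(Q,\partial Q)\in Z$.
\item $Z$ has codimension at least $g-2k$. Moreover, for every pair $(Q_0,\dot Q_0)$ with $Q_0$ non-degenerate, there is
$(Q_1,\dot Q_1)$ with $(Q_0,Q_1,\dot Q_0,\dot Q_1)\notin Z$.
\end{enumerate}
\end{theorem}

The reason is that the pencil has infinitesimal automorphisms: if $\varepsilon^2=0$, then multiplication by
$1+\varepsilon\lambda$ preserves $\bq$ for every $\lambda\in K[x]/(h)$. The map sending a triple with a basis to its
pencil is therefore highly inseparable. Few tuples of polynomials of bounded degree satisfy a given differential
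equation, and this gives Theorem~\ref{thm:main}.

\subsection{What is new, and relation to earlier work}
The use of pencils of quadrics to count points on hyperelliptic curves is due to Bhargava \cite{Bh} and to Bhargava,
Gross and Wang \cite{BGW}, building on Wood \cite{Wo} and Wang \cite{Wa}. The geometry of such pencils in characteristic
$2$ was studied by Bhosle \cite{Bho}. Our count for odd $k$ is a function field version of Bhargava's, with vector bundles
in place of fundamental domains as in \cite{HLN,Da}. That descent by $p$ in characteristic $p$ is governed by differential
operators is an idea found in the work of Voloch \cite{Vo} and of Buium and Voloch \cite{BV} on individual curves. The
ingredients added here are Theorem~\ref{thm:ode}, its use in a count of orbits, and the treatment of even $k$, where the
natural lattices have the wrong degree and we average over intermediate ones. No result on Selmer groups is used.

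\subsection{Organisation}
Section~\ref{sec:prelim} contains elementary lemmas. Theorem~\ref{thm:ode} is proved in \S\ref{sec:ode}, together with a
variant which removes the deepest part of the cusp. Integral models of the pencils are constructed in
\S\ref{sec:models} and counted in \S\ref{sec:count}, where Theorem~\ref{thm:main} is proved.

\section{Notation and conventions}\label{sec:notation}
We write $\Ks\subset\Kb$ for separable and algebraic closures of $K$. The derivation $\partial$ has kernel $K^2$ on $K$,
extends uniquely to $\Ks$, and acts on polynomials and forms through their coefficients. For $a\in K[x]$ we put
$a_t=\partial a$ and $a_x=da/dx$. The polar form of a quadratic form $Q$ is $B(y,z)=Q(y+z)+Q(y)+Q(z)$. It is alternating,
and $Q$ is called non-degenerate if $B$ is. A pencil is an ordered pair of quadratic forms on one vector space, and an
isomorphism of pencils is a linear isomorphism preserving each of the two forms.

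We identify sections of $\cO(b)$ on the $t$-line $\PP^1_t$ with polynomials of degree at most $b$. For a real number $a$
we put $a_+=\max(a,0)$, and for a sequence $e=(e_1\leq\dots\leq e_n)$ of real numbers
\[
\alpha(e)=\sum_{i<j}(e_j-e_i),\qquad N(e)=\sum_{i<j}(-e_i-e_j)_+,\qquad\Delta(e)=\sum_i(-2e_i)_+ .
\]
Constants implied by $O(\cdot)$ depend only on $g$; those implied by $\ll$ may also depend on $q$.

\section{Preliminaries}\label{sec:prelim}

\subsection{The pencil of a triple}
A \emph{triple} over a field $F$ of characteristic $2$ is $(u,h,w)\in F[x]^3$ with $\deg h=m$. Put $L=F[x]/(h)$ and
$M=L^2$, let $\theta$ be multiplication by $x$ on $M$, and write $y\wedge z=y_1z_2+y_2z_1$. Changing $y_1$ or $y_2$ by a
multiple of $h$ changes $\bq(y)$ by a multiple of $h^2$, so \eqref{eq:pencil} defines quadratic forms $Q_i$ on $M$. Their
polar forms are $B_i(y,z)=\Res(x^i(y\wedge z)/h)$. The form $B_0$ is non-degenerate, and
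\begin{equation}\label{eq:basic}
B_i(y,z)=B_0(\theta^iy,z),\qquad Q_{i+2}(y)=Q_i(\theta y),\qquad
\frac{\bq(y)}{h^2}\equiv\sum_{i\geq0}Q_i(y)\,x^{-i-1}\pmod{F[x]} .
\end{equation}
So the pencil determines $\theta$, the polynomial $h$ up to a scalar, and $\bq/h^2$ modulo $F[x]$. Since
$y\wedge\lambda y=0$,
\begin{equation}\label{eq:lie}
B_i(y,\lambda y)=0\qquad(\lambda\in L,\ y\in M).
\end{equation}
For $a,a'\in F^\times$ and $b\in F[x]$, the triples
\begin{equation}\label{eq:moves}
(a^2u,\ aa'h,\ a'^2w)\qquad\text{and}\qquad(u,\ h,\ w+b^2u+bh)
\end{equation}
have pencils isomorphic to that of $(u,h,w)$: their forms are $Q_i(y_1/a',y_2/a)$ and $Q_i(y_1+by_2,y_2)$.

\begin{lemma}\label{lem:aut}
Let $h$ be irreducible.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $h\nmid u$, the pencil of $(u,h,w)$ has at most two automorphisms.
\item If the pencils of $(u,h,w)$ and $(u',h,w')$ are isomorphic, then $u'w'\equiv uw+b^2+bh\pmod{h^2}$ for some
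$b\in F[x]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:basic}, an isomorphism is an $L$-linear map $\gamma$ with $\bq'=\bq\circ\gamma$. Comparing polar forms gives
$\det\gamma=1$.

(a) The reduction of $\bq$ modulo $h$ is the additive map $y\mapsto uy_1^2+wy_2^2$. Its kernel is a proper $L$-subspace of
$M$ and contains all $\gamma y+y$. If the kernel is $0$, then $\gamma=1$. Otherwise it is a line $Lz$, and $\det\gamma=1$
forces $\gamma y=y+a(y\wedge z)z$ with $a\in L$. Writing $\bq(z)=h\beta$ with $\beta\in L$, we get
$\bq(\gamma y)+\bq(y)=h\,(y\wedge z)^2(a+a^2\beta)$. So $a+a^2\beta=0$, which has at most two solutions.

(b) The matrix $\gamma$ is a product of elementary matrices, and these lift to $F[x]$. An elementary substitution acts as
the second operation in \eqref{eq:moves}, or as the same operation with $u$ and $w$ exchanged. The former adds
$(bu)^2+(bu)h$ to $uw$, the latter is similar, and the map $b\mapsto b^2+bh$ is additive.
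\end{proof}

\subsection{Lattices}\label{subsec:lattices}
Fix $\nu\in\{0,1\}$. A \emph{lattice} in a $K$-vector space is a vector bundle on $\PP^1_t$ with that generic fibre. The
following is the splitting theorem for vector bundles on the projective line, valid over any field \cite{HM}.

\begin{fact}\label{fact:split}
Every lattice $V$ can be written $V=\bigoplus_i\cO(-a_i\infty)\,v_i$ for a basis $(v_i)$ and integers
$a_1\leq a_2\leq\cdots$, and the $a_i$ depend only on $V$.
\end{fact}

We call such a basis \emph{reduced}, call the numbers $e_i=a_i+\nu/2$ the \emph{heights} of $V$, and put
$\hgt V=\sum e_i=\frac\nu2\operatorname{rank}V-\deg V$. We use three immediate consequences.
\begin{enumerate}[label=(L\arabic*),ref=(L\arabic*),leftmargin=*]
\item\label{L1} If a bilinear form $B$ on $V$ has values in $\cO(\nu)$, then $B(v_i,v_j)$ is a polynomial of degree at most
$e_i+e_j$. In particular it is $0$ if $e_i+e_j<0$.
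\item\label{L2} Let $V\subseteq W$ be lattices in the same space, and $(z_a)$ a reduced basis of $W$ with heights
$\omega_a$. Then $v_i=\sum_a\phi_{ai}z_a$ with polynomials $\phi_{ai}$ of degree at most $e_i-\omega_a$. Hence
$e_i\geq\omega_i$, as otherwise $v_1,\dots,v_i$ would lie in the span of $z_1,\dots,z_{i-1}$.
\item\label{L3} A lattice of rank $n$ has at least $q^{\alpha(e)}$ reduced bases: one may add $\sum_{i<j}p_{ij}v_i$ to
$v_j$, for any polynomials $p_{ij}$ of degree at most $e_j-e_i$.
\end{enumerate}

\subsection{Zeros of differential polynomials}

\begin{lemma}\label{lem:SZ}
Let $\Phi\neq0$ be a polynomial over $\Kb$ in $2r$ variables of degree at most $D$, and let $A$ be an invertible affine
transformation of $K^r$. Let $z_i$ range over the elements of $\F_q[t]$ of degree at most $N_i$, where the $N_i$ are
integers with $N_i\geq N_0\geq0$. Then the proportion of $z=(z_1,\dots,z_r)$ with $\Phi(Az,\partial(Az))=0$ is at most
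$Dq^{-N_0/2}$.
\end{lemma}

\begin{proof}
Write $z_i=X_i+tY_i$ with $X_i,Y_i\in\F_q[t^2]$, so that $\partial z_i=Y_i$. The $X_i$ and $Y_i$ range independently over
sets with at least $q^{N_0/2}$ elements. The vector $(Az,\partial(Az))$ is an invertible affine function of $(X,Y)$, so
the condition is the vanishing of a non-zero polynomial of degree at most $D$ in $(X,Y)$. Apply the Schwartz--Zippel lemma
\cite{Sc}.
\end{proof}

\section{The differential equation}\label{sec:ode}
Throughout this section $1\leq k<g/2$, and dimensions are taken over $\Kb$.

\subsection{Proof of Theorem~\ref{thm:ode}}
\begin{proof}
\emph{Step 1: the parametrisation.} Let $\mathcal Y$ be the variety over $\F_2$ of triples with $\deg u=k$, $h$ monic of
degree $m$, and $\deg w<m$. It is smooth of dimension $n+k+1$. Identify $M$ with $n$-space by means of the basis
$1,x,\dots,x^{m-1}$ of $L$. We obtain a morphism over $\F_2$,
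\[
\rho\colon\GL_n\times\mathcal Y\to\cV,\qquad(\gamma,u,h,w)\mapsto(Q_0\circ\gamma,\ Q_1\circ\gamma).
\]
Let $T\rho$ be the induced map of tangent bundles, and let $Z$ be the closure of its image in $T\cV=\cV\times\cV$.

\emph{Step 2: proof of \textup{(a)}.} By the first operation in \eqref{eq:moves} we may assume that $h$ is monic. We look
for $b=\sum_{i=0}^{m-k}b_ix^{m-k-i}$ with $\deg(w+b^2u+bh)<m$. The vanishing of the coefficient of $x^{2m-k}$ is an
equation of the form $u_0b_0^2+b_0+w_0=0$, which has a root in $\Ks$. For $1\leq i\leq m-k$, the coefficient of
$x^{2m-k-i}$ is $b_i$ plus a polynomial in $b_0,\dots,b_{i-1}$. So $b$ exists over $\Ks$, and by the second operation in
\eqref{eq:moves} we have $Q=\rho(\xi)$ for some $\Ks$-point $\xi$. As $\rho$ is defined over $\F_2$, the chain rule gives
$(Q,\partial Q)=T\rho(\xi,\partial\xi)\in Z$.

\emph{Step 3: the dimension.} For $a\in\Kb^\times$, the automorphism
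\[
(\gamma,u,h,w)\mapsto\bigl(\operatorname{diag}(a^{-1}I_m,aI_m)\,\gamma,\ a^2u,\ h,\ a^{-2}w\bigr)
\]
of $(\GL_n\times\mathcal Y)_{\Kb}$ leaves $\rho$ unchanged. Hence the image of $T\rho$ is the union of the images of the
tangent spaces at the points where $u$ is monic. These points form a variety of dimension $n^2+n+k$, and each tangent
space has dimension $n^2+n+k+1$. By \eqref{eq:lie}, for $\lambda\in L$ and $\varepsilon^2=0$,
\[
Q_i\bigl((1+\varepsilon\lambda)y\bigr)=Q_i(y)+\varepsilon B_i(y,\lambda y)=Q_i(y).
\]
So the kernel of $d\rho$ contains the $m$-dimensional space of tangent vectors $(\lambda\gamma,0)$. Since
$\dim\cV=n^2+n$,
\[
\dim Z\leq(n^2+n+k)+(n^2+n+k+1-m)=2\dim\cV-(g-2k).
\]

\emph{Step 4: the fibres.} The group $\GL_n(\Kb[\varepsilon])$ acts on $T\cV(\Kb)=\cV(\Kb[\varepsilon])$ and preserves $Z$.
It acts transitively on the forms $Q_0+\varepsilon\dot Q_0$ with $Q_0$ non-degenerate. Indeed, all non-degenerate forms
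over $\Kb$ are equivalent, and every quadratic form can be written $y\mapsto B_0(y,Xy)$ for some matrix $X$. If $Z$
contained the whole fibre over one such pair $(Q_0,\dot Q_0)$, it would contain all these fibres. Their union is dense,
which contradicts Step~3.
\end{proof}

\subsection{Special triples}
A triple over $K$ is \emph{special} if $\bq(y)$ is congruent modulo $h^2$ to an element of $K$, possibly $0$, for some
non-zero $y\in M$. This property is unchanged when the whole triple is multiplied by an element of $K^\times$. We have to
exclude special triples before counting pencils, and we do so by a differential equation for the curve itself.

\begin{proposition}\label{prop:special}
Let $\mathcal A$ be the affine space of pairs $(h,f)$ with $\deg h\leq m$ and $\deg f\leq2m$. There is a non-zero
polynomial $\Psi_k$ on $(\mathcal A\times\mathcal A)_{\Kb}$ with the following property. Let $h\in K[x]$ be irreducible
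and separable of degree $m$, and let $f=v^2+hv+uw$ with $u$ irreducible of degree $k$, $\deg v<k$ and $\deg w\leq2m-k$. If
$(u,h,w)$ is special, then $\Psi_k(h,f,\partial h,\partial f)=0$.
\end{proposition}

\begin{proof}
Let $\bq(y)\equiv a\in K$ with $y\neq0$. If $a\neq0$, replace $(u,w,y_2)$ by $(u/a,aw,y_2/a)$. This does not change $f$,
so we may assume $a\in\{0,1\}$. Differentiating the congruence with respect to $x$ and to $t$ gives
\[
u_xy_1^2+h_xy_1y_2+w_xy_2^2\equiv0,\qquad u_ty_1^2+h_ty_1y_2+w_ty_2^2\equiv0\pmod h .
\]
Hence the resultant of these two binary forms,
\[
R=(u_xw_t+u_tw_x)^2+(u_xh_t+u_th_x)(h_xw_t+h_tw_x),
\]
vanishes at every root of $h$. Moreover $u_x$ and $u_t$ do not both vanish at a root of $h$. Otherwise they would be
zero, as $h$ is irreducible of degree $m>k$, and $u\in K^2[x^2]$ would be a square.

Now regard $u_t,v_t,w_t,h_t$ as independent variables, with the same degree bounds as $u,v,w,h$. The eight polynomials
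have $2(3m+3+k)$ coefficients in all. Let $\Sigma$ be the constructible set on which $\deg u=k$, $h$ is separable of
degree $m$, and $R=0$ and $(u_x,u_t)\neq(0,0)$ at every root of $h$. Fix all variables except $w_t$. At a root of $h$ we
have $h_x\neq0$, and $R$ is a polynomial in the value of $w_t$ whose non-constant part is
\[
u_x^2\,w_t^2+(u_xh_t+u_th_x)\,h_x\,w_t .
\]
This part is not identically zero. So the values of $w_t$ at the $m$ roots lie in a finite set. These values are
independent linear functions of $w_t$, because $2m-k\geq m-1$. Therefore $\dim\Sigma\leq2(3m+3+k)-m$.

Map $\Sigma$ to $\mathcal A\times\mathcal A$ by $(h,\ v^2+hv+uw,\ h_t,\ h_tv+hv_t+u_tw+uw_t)$. Multiplying $u,u_t$ by a
non-zero scalar and $w,w_t$ by its inverse preserves $\Sigma$ and this map. As $\dim\mathcal A=3m+2$, the image has
dimension at most
\[
2(3m+3+k)-m-1=2\dim\mathcal A-(g-2k).
\]
Take for $\Psi_k$ a non-zero polynomial vanishing on it.
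\end{proof}

\section{Integral models}\label{sec:models}

\subsection{Good pairs}
Let $s$ be an integer with $1\leq s\leq d/2$; it will be a small multiple of $d$. For $(h,f)\in\cF_d$ let $h_0$ and $f_0$
be the coefficients of $x^m$ in $h$ and of $x^{2m}$ in $f$. We regard the coefficients of $h$ as sections of $\cO(d)$, so
that zeros at $t=\infty$ are counted.

\begin{definition}\label{def:good}
The pair $(h,f)\in\cF_d$ is \emph{good} if:
\begin{enumerate}[label=(G\arabic*),ref=(G\arabic*),leftmargin=*]
\item\label{G1} $C$ is smooth of genus $g$ and has no rational point above $x=\infty$, and $h$ is irreducible and
separable of degree $m$ over $K$;
\item\label{G2} $\Psi_k(h,f,\partial h,\partial f)\neq0$ for $1\leq k<g/2$;
\item\label{G3} the greatest common divisor of the coefficients of $h$ has degree at most $s$, and so has the part of the
divisor of $h_0$ which is supported at its multiple points.
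\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:good}
The proportion of pairs in $\cF_d$ which are not good is $\ll q^{-s/3}$.
\end{lemma}

\begin{proof}
The conditions that $C$ be smooth of genus $g$ and $h$ separable of degree $m$ hold on a dense open subset of
$\mathcal A$. By Lemma~\ref{lem:SZ}, they and \ref{G2} fail for a proportion $\ll q^{-d/2}$. A reducible $h$ is a product
of two elements of $\F_q[t,x]$ of degree less than $m$ in $x$, whose degrees in $t$ have sum at most $d$. There are
$\ll dq^{md}$ such products, a proportion $\ll dq^{-d}$ of all $h$. A rational point above $\infty$ gives $f_0=y^2+h_0y$
for a polynomial $y$ of degree at most $d$, which happens for a proportion at most $q^{-d}$.

The coefficients of $h$ have a common divisor of degree $j$ for a proportion $\ll q^jq^{-(m+1)j}$. If the second condition
in \ref{G3} fails, then $h_0$ vanishes on twice an effective divisor of some degree $j\geq s/3$, and for given $j$ this
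happens for a proportion $\ll q^jq^{-2j}$. Sum over $j$.
\end{proof}

In the rest of this section $(h,f)$ is good and $P$ is an unexpected point of $C$ of degree $k<g/2$. By \ref{G1},
$x(P)\neq\infty$. So $P$ is defined by $u(x)=0$, $y=v(x)$, with $u$ irreducible of degree $k$ and $\deg v<k$, and
\[
f+v^2+hv=uw,\qquad\deg w\leq2m-k .
\]
Write $h=c\tilde h$, where $c\in H^0(\PP^1_t,\cO(s_0))$ is the greatest common divisor of the coefficients. Thus
$s_0\leq s$; put $d'=d-s_0$. From now on $M$, $\bq$, $Q_i$ and $B_i$ refer to the triple
\[
\tau=(u/c,\ \tilde h,\ w/c),
\]
for a normalisation of $u$ which is chosen below. By \ref{G2} and Proposition~\ref{prop:special}, $\tau$ is not special.

Given $\nu\in\{0,1\}$, we say that a bilinear form is \emph{integral} on a lattice if it has values in $\cO(\nu)$. A
quadratic form $Q'$ is \emph{integral} if its polar form is integral and $cQ'$ has values in $\cO(\nu+s_0)$. In a reduced
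basis, $cQ'(v_i)$ is then a polynomial of degree at most $2e_i+s_0$.

\subsection{The lattices}
Let $S=\PP^1_x\times\PP^1_t$ over $\F_q$, with $x=x_1/x_0$, and let $\pr\colon S\to\PP^1_t$ be the projection. We
trivialise the line bundles $\cO(a,b)$ over $\operatorname{Spec}K[x]$ in the standard way. Let $H\subset S$ be the divisor
$\tilde h=0$, of bidegree $(m,d')$. It contains no fibre of $\pr$, so it is an integral curve, finite and flat over
$\PP^1_t$.

\begin{proposition}\label{prop:lattices}
For a suitable normalisation of $u$ and a suitable $\nu\in\{0,1\}$, there are locally free sheaves $\cE_\ell$ of rank $2$
on $H$, for $\ell\geq0$ with $\ell\equiv k\pmod2$, such that:
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $\Lambda_\ell=\pr_*\cE_\ell$ is a lattice in $M$ with $\hgt\Lambda_\ell=\ell d'$, and $\cE_{\ell+2}$ is the subsheaf
of sections of $\cE_\ell$ divisible by $x_0$;
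\item $Q_0,\dots,Q_\ell$ are integral on $\Lambda_\ell$;
\item if $k$ is even and $y,z$ are local sections of $\Lambda_0$ such that the section $y\wedge z$ of $\det\cE_0$ is
divisible by $x_0$, then $B_1(y,z)$ is a local section of $\cO(\nu)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{A binary form on $S$.} Put $\cN=\cO(m,d)$. Equation \eqref{eq:C} defines a double cover of $S$ with algebra
$\cO_S\oplus\cN^{-1}$. Let $E$ be the double dual over $\cO_S$ of the ideal sheaf of the closure of $P$. It is a reflexive
sheaf on a regular surface, hence locally free, and it has rank $2$. Multiplication by the coordinate $y$ extends to a map
$\mu\colon E\to E\otimes\cN$ of trace $h$. So
\[
\bq_E(e)=e\wedge\mu e\in\det E\otimes\cN
\]
is a quadratic form with polar form $h\,(e\wedge e')$.

Restricting to the generic fibre of $\pr$ shows that $\det E\simeq\cO(-m-k,\nu+d')$ for an integer $\nu$. After twisting
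$E$ by some $\cO(0,b)$ we have $\nu\in\{0,1\}$. Over $K[x]$ the module $E$ has the basis $\mathsf e_1=u$,
$\mathsf e_2=y+v$, and
\[
\mu\mathsf e_1=v\,\mathsf e_1+u\,\mathsf e_2,\qquad\mu\mathsf e_2=w\,\mathsf e_1+(h+v)\,\mathsf e_2 .
\]
We normalise $u$, by a factor in $K^\times$, so that $\mathsf e_1\wedge\mathsf e_2$ is the standard generator of $\det E$.
Then $\bq_E(y_1\mathsf e_1+y_2\mathsf e_2)=uy_1^2+hy_1y_2+wy_2^2$, which reduces to $c\,\bq$.

(a) Put $E_\ell=E(j,0)$ with $2j=2m+k-2-\ell$, and $\cE_\ell=E_\ell|_H$. Multiplication by $x_0$ embeds $\cE_{\ell+2}$ in
$\cE_\ell$, compatibly with the identifications of their generic fibres with $M$. We have
\begin{equation}\label{eq:det}
\det E_\ell=\cO(-2-\ell,\nu)(H),\qquad\det E_\ell\otimes\cN=\cO(-2-\ell,\nu+s_0)(2H).
\end{equation}
Since $\chi(\cO_H)=m+d'-md'$, the Riemann--Roch theorem gives
\[
\chi(\cE_\ell)=2(m+d'-md')+(m-2-\ell)d'+m(\nu+d')=n+m\nu-\ell d'.
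\]
So $\deg\Lambda_\ell=m\nu-\ell d'$ and $\hgt\Lambda_\ell=\ell d'$.

(b), (c) For $r=1,2$ and $b\in\Z$, the sequence $0\to\cO(-2,b)\to\cO(-2,b)(rH)\to\cO(-2,b)(rH)|_{rH}\to0$ has a connecting
map
\begin{equation}\label{eq:res}
\pr_*\bigl(\cO(-2,b)(rH)|_{rH}\bigr)\longrightarrow R^1\pr_*\cO(-2,b)=\cO(b).
\end{equation}
On the generic fibre it is $a\mapsto\Res(a/\tilde h^r)$, as one sees from the covering by $\{x_0\neq0\}$ and
$\{\tilde h\neq0\}$.

Let $y,z$ be local sections of $\Lambda_\ell$ and $0\leq i\leq\ell$. By \eqref{eq:det} we may apply \eqref{eq:res} with
$(r,b)=(1,\nu)$ to $x_0^{\ell-i}x_1^i(y\wedge z)$, and the result is $B_i(y,z)$. In the situation of (c) we apply it to
$x_1(y\wedge z)/x_0$ instead. Next, the value of $\bq_E$ on a local lift of $y$ to $E_\ell$ is independent of the lift
modulo $\tilde h^2$, because the polar form is divisible by $\tilde h$. So $x_0^{\ell-i}x_1^i\,\bq_E(y)$ is a section of
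$\cO(-2,\nu+s_0)(2H)|_{2H}$. Its image under \eqref{eq:res} is $cQ_i(y)$.
\end{proof}

\subsection{Admissible lattices}
If $k$ is odd, we call $V=\Lambda_1$ the only \emph{admissible} lattice.

Let $k$ be even, and put $W=\Lambda_0$ and $\Lambda=\Lambda_2$. A rational section of $\cE_2$ is regular if and only if its
products with $x_0$ and $x_1$ are regular. Hence
\begin{equation}\label{eq:Lambda}
\Lambda=W\cap\theta^{-1}W .
\end{equation}
The form $B_0$ is non-degenerate and integral on $W$, and $\hgt W=0$. So it identifies $W$ with $W^\vee(\nu)$, and the
heights $\omega_a$ of $W$ satisfy
\begin{equation}\label{eq:sym}
\omega_{n+1-a}=-\omega_a .
\end{equation}

The scheme $D=H\cap\{x_0=0\}$ is isomorphic to the divisor of $h_0/c$, which has degree $d'$, and $W/\Lambda$ is a free
$\cO_D$-module of rank $2$. There is at most one $L$-line $Y\subset M$ with $\hgt(W\cap Y)<0$, since two of them would give
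a sublattice of $W$ of negative height. If it exists, we call it the \emph{destabilising line}. At a simple point of $D$
the local ring of $H$ is a discrete valuation ring with uniformiser $x_0$. So the image of $W\cap Y$ in the
two-dimensional fibre of $W/\Lambda$ at that point is contained in a line, the reduction of $Y$.

For even $k$ we call a lattice $V$ \emph{admissible} if $\Lambda\subset V\subset W$, the module $V/\Lambda$ is a direct
summand of rank one of $W/\Lambda$, and, in case $Y$ exists, $V/\Lambda$ differs from the reduction of $Y$ at every simple
point of $D$.

\begin{lemma}\label{lem:admissible}
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item If $k$ is even, there are at least $q^{d'}$ admissible lattices.
\item An admissible lattice $V$ has $\hgt V=d'$, and $B_0$ and $B_1$ are integral on it.
\item Its heights satisfy $e_i+e_{n-i}\geq-3s$ for $1\leq i<n$. If $k$ is even, then also $e_{m-1}+e_m\geq-3s$.
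\end{enumerate}
\end{lemma}

\begin{proof}
(a) A free module of rank $2$ over a finite local ring $R$ has at least $|R|+1$ direct summands of rank one. At each
point of $D$ at most one of them is excluded.

(b) For odd $k$ this is Proposition~\ref{prop:lattices}. For even $k$ the quotient $W/V$ has degree $d'$. For local
sections $y,z$ of $V$, the section $y\wedge z$ vanishes on $D$, so Proposition~\ref{prop:lattices}(c) applies.

(c) Let $(v_i)$ be a reduced basis of $V$, and $M_i$ the span of $v_1,\dots,v_i$. If $B_0$ and $B_1$ vanish on
$M_i\times M_{n-i}$, then $M_i$ is the orthogonal complement of $M_{n-i}$ for $B_0$, and $\theta M_i\subseteq M_i$ by
\eqref{eq:basic}. As $L$ is a field of degree $m$, this forces $i=m$, and then $M_m$ is an $L$-line. By \ref{L1} we
conclude that $e_i+e_{n-i}\geq0$ for $i\neq m$.

Let $k$ be odd and suppose $2e_m<-3s$. Then $Q_0$ and $Q_1$ vanish on $M_m$, which is therefore an $L$-line. By
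\eqref{eq:basic} all $Q_i$ vanish on it, and so does $\bq$. Thus $\tau$ is special, a contradiction.

Let $k$ be even. It suffices to prove the last inequality, since $2e_m\geq e_{m-1}+e_m$. Suppose $e_{m-1}+e_m<-3s$. The
alternating forms $B_0,B_1$ vanish on $M_m$, so $M_m$ is an $L$-line. As
\[
\hgt(W\cap M_m)\leq\hgt(V\cap M_m)=e_1+\dots+e_m<0,
\]
it is the destabilising line $Y$. Let $D'$ be the part of $D$ supported at multiple points, viewed as a divisor on
$\PP^1_t$. Its degree is at most $s$ by \ref{G3}. Admissibility gives $V\cap Y\subseteq\Lambda(D')$. The forms
$Q_0,Q_1,Q_2$ are integral on $\Lambda$, so on $V\cap Y$ their products with $c$ have values in $\cO(\nu+s_0)(2D')$. They
therefore vanish at $v_i$ when $i\leq m$ and $2e_i<-3s$, and in particular for $i<m$. By \eqref{eq:lie} their polar forms
vanish on $Y$, so they vanish on $M_{m-1}$.

As $M_{m-1}$ is a hyperplane in the $m$-dimensional space $Y$, there is a non-zero $y\in Y$ with
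$y,\theta y,\dots,\theta^{m-2}y\in M_{m-1}$. By \eqref{eq:basic}, $Q_i(y)=0$ for $0\leq i\leq2m-2$. If $a$ is the
representative of $\bq(y)$ of degree less than $2m$, this says that $a/\tilde h^2$ vanishes to order at least $2m$ at
$x=\infty$. So $a\in K$, and again $\tau$ is special.
\end{proof}

\subsection{Recovering the curve}

\begin{lemma}\label{lem:fibre}
Fix $c$. A given isomorphism class of pencils arises, by the construction above, from at most $q^{(m+1)d+O(s)}$ good
pairs.
\end{lemma}

\begin{proof}
The pencil determines $\tilde h$ up to $\F_q^\times$, so we may fix $h$. Suppose that $(h,f)$ and $(h,f')$ give isomorphic
pencils. Multiplying the congruence of Lemma~\ref{lem:aut}(b) by $c^2$, we find
\[
G:=f+f'=b^2+bh+ah^2\qquad(a,b\in K[x]).
\]
Reducing $b$ modulo $h$, we may assume $\deg b<m$, and then $a\in K$.

Consider the lattice $\cO(d)^{m+1}$ in the space of polynomials of degree at most $m$ in $x$. Let $\mathcal P$ be its
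quotient by the subbundle $\cO(s_0)\tilde h$. It is globally generated, of rank $m$ and degree $(m+1)d-s_0$, so
$h^0(\mathcal P)\leq(m+1)d+m$. We claim that the image of $b$, which determines $b$, is a global section of $\mathcal P$.

Fix a place of $K$ and local trivialisations, so that $h$ and $G$ have integral coefficients and some coefficient
$\tilde h_i$ of $\tilde h$ is a unit. Extend the valuation to $K(z)$, where $z^2+z=a$. The polynomial $\hat b=b+zh$
satisfies $\hat b^2+h\hat b=G$, so it has integral coefficients by Gauss's lemma. Hence so has
\[
b+(b_i/\tilde h_i)\,\tilde h=\hat b+(\hat b_i/\tilde h_i)\,\tilde h,
\]
where $b_i$ and $\hat b_i$ are the corresponding coefficients. This proves the claim.

Finally, for a given $b$, any two possible values of $c^2a$ differ by a section of $\cO(2s_0)$.
\end{proof}

\section{Counting pencils}\label{sec:count}

\subsection{The cusp}
Part (a) of the next lemma plays the role of the cusp estimate in \cite{Bh}.

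\begin{lemma}\label{lem:cusp}
Let $\sigma\geq0$, let $e_1\leq\dots\leq e_n$ satisfy $e_i+e_{n-i}\geq-\sigma$ for $1\leq i<n$, and put $r=e_n-e_1$.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item $2N(e)+2\Delta(e)\leq\alpha(e)-r/2+O(\sigma)$.
\item If moreover $e_{m-1}+e_m\geq-\sigma$, then
$2N(e)+\Delta(e)+\sum_{i\leq m}(e_n-e_i)\leq\alpha(e)-r/2+O(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $I$ be the set of pairs $i<j$ with $i+j<n$. The other pairs contribute $O(\sigma)$ to $N(e)$. For $(i,j)\in I$ put
\[
\rho_{ij}=e_{n-j}-e_i,\qquad\rho'_{ij}=e_{n-i}-e_j,\qquad\epsilon_{ij}=\rho_{ij}+\rho'_{ij}-2(-e_i-e_j)_+ .
\]
Both $\rho_{ij}$ and $\rho'_{ij}$ are non-negative and at least $-e_i-e_j-\sigma$. Hence
\begin{equation}\label{eq:eps}
\epsilon_{ij}\geq|\rho_{ij}-\rho'_{ij}|-2\sigma .
\end{equation}
The $\rho_{ij}$ are the differences $e_b-e_a$ with $a<b$ and $a+b<n$, each occurring once. The $\rho'_{ij}$ are those with
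$a<b<n$ and $a+b>n$. So
\[
\alpha(e)=\sum_I(\rho_{ij}+\rho'_{ij})+\sum_{i<m}(e_{n-i}-e_i)+\sum_{i<n}(e_n-e_i).
\]
The hypothesis also gives
\begin{equation}\label{eq:Delta}
\Delta(e)\leq\sum_{i<m}(e_{n-i}-e_i)+O(\sigma)\leq\sum_{i<m}(e_n-e_i)+O(\sigma).
\end{equation}
As $m\geq4$, the pairs $(1,m)$ and $(m-1,m)$ are distinct elements of $I$. Therefore
\begin{equation}\label{eq:slack}
\alpha(e)-2N(e)-\Delta(e)\geq\epsilon_{1,m}+\epsilon_{m-1,m}+\sum_{i<n}(e_n-e_i)-O(\sigma).
\end{equation}

We claim that in both cases $\alpha(e)$ exceeds the left-hand side of the asserted inequality by at least
$\epsilon_{1,m}+(e_n-e_m)-O(\sigma)$. In (a) this follows from \eqref{eq:slack} and \eqref{eq:Delta}. In (b), after
subtracting $\sum_{i\leq m}(e_n-e_i)$, the term $e_n-e_{m+1}$ remains in \eqref{eq:slack}, and the extra hypothesis gives
$\epsilon_{m-1,m}\geq e_{m+1}-e_m-2\sigma$. This proves the claim.

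Finally $\rho_{1,m}=e_m-e_1$ and $\rho'_{1,m}\leq e_n-e_m$. By \eqref{eq:eps},
\[
\epsilon_{1,m}+(e_n-e_m)\geq\max(e_m-e_1,\ e_n-e_m)-2\sigma\geq r/2-2\sigma .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:convex}
Let $\omega$ and $e$ be non-decreasing sequences with $\omega_i\leq e_i$ and $\omega_{n+1-i}=-\omega_i$ for all $i$. Then
\[
\sum_{a,i}(\omega_a-e_i)_+\leq N(\omega)+N(e)+\sum_{i\leq m}(e_n-e_i),\qquad
\alpha(\omega)=2N(\omega)+\Delta(\omega).
\]
\end{lemma}

\begin{proof}
The first sum is $\sum_{i,j}(-\omega_j-e_i)_+$. For $i<j$, the numbers $-\omega_j-e_i$ and $-\omega_i-e_j$ lie between
$-e_i-e_j$ and $-\omega_i-\omega_j$, and have the same sum as these two. By convexity,
\[
(-\omega_j-e_i)_++(-\omega_i-e_j)_+\leq(-\omega_i-\omega_j)_++(-e_i-e_j)_+ .
\]
The term with $j=i$ vanishes for $i>m$, as then $e_i\geq\omega_i\geq0$. For $i\leq m$ it is at most $e_n-e_i$, because
$-\omega_i\leq\omega_n\leq e_n$. For the identity, note that
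$\alpha(\omega)=\sum_{i,j}(\omega_j-\omega_i)_+=\sum_{i,j}(-\omega_j-\omega_i)_+$.
\end{proof}

\subsection{The number of pencils}

\begin{proposition}\label{prop:count}
Fix $k<g/2$ and $c$. The pencils attached in \S\ref{sec:models} to unexpected points of degree $k$, for good pairs with
this $c$, fall into
\[
\ll d^{2n}\,q^{(2n+2)d-d/(4n)+O(s)}
\]
isomorphism classes.
\end{proposition}

\begin{proof}
\emph{Step 1: records.} For each class choose one good pair and one point giving rise to it. A \emph{frame} consists of an
admissible lattice $V$ with a reduced basis $(v_i)$ and, if $k$ is even, a reduced basis $(z_a)$ of $W$. Its \emph{record}
consists of three items:
\begin{itemize}[leftmargin=*]
\item the \emph{type}, namely the heights $e$ of $V$ and, if $k$ is even, the heights $\omega$ of $W$;
\item the \emph{first part}, which for odd $k$ is $Q_0$ written in the basis $(v_i)$, and for even $k$ is $Q_0$ written in
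the basis $(z_a)$ together with the matrix $(\phi_{ai})$ of \ref{L2};
\item the form $Q_1$ written in the basis $(v_i)$.
\end{itemize}
The type determines $\nu$, and the record determines the isomorphism class. Give a record the weight $q^{-\alpha(e)}$ if
$k$ is odd, and $q^{-\alpha(e)-\alpha(\omega)-d'}$ if $k$ is even. Two frames of one pencil with the same record differ by
an automorphism, so by Lemma~\ref{lem:aut}(a) at most two frames share a record. By \ref{L3} and
Lemma~\ref{lem:admissible}(a), the records belonging to one class have total weight at least $\frac12$. It therefore
suffices to bound the total weight of all records. We fix the type, put $r=e_n-e_1$, and use $\sum e_i=d'$.

\emph{Step 2: the first part.} We have
\[
\sum_{i<j}(e_i+e_j)_+=(n-1)d'+N(e),\qquad\sum_i(2e_i)_+=2d'+\Delta(e).
\]
So for odd $k$ there are at most $q^{(n+1)d'+N(e)+\Delta(e)+O(s)}$ first parts. For even $k$ there are likewise at most
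$q^{N(\omega)+\Delta(\omega)+O(s)}$ choices of $Q_0$. The number of matrices $\phi$ is at most $q$ to the power
\[
\sum_{a,i}(e_i-\omega_a)_++O(1)=nd'+\sum_{a,i}(\omega_a-e_i)_++O(1).
\]
Lemma~\ref{lem:convex} applies, by \ref{L2} and \eqref{eq:sym}. So the number of first parts multiplied by the weight is at
most $q^{X_0+O(s)}$, where
\[
X_0=\begin{cases}(n+1)d'+N(e)+\Delta(e)-\alpha(e)&\text{if $k$ is odd},\\
(n-1)d'+N(e)+\sum_{i\leq m}(e_n-e_i)-\alpha(e)&\text{if $k$ is even}.\end{cases}
\]

\emph{Step 3: the form $Q_1$.} Fix the first part. By Lemma~\ref{lem:admissible}(b) there are at most
$q^{(n-1)d'+N(e)+O(1)}$ choices of $B_1$. Put $\Lambda'=V$ for odd $k$ and $\Lambda'=\Lambda$ for even $k$, so that $Q_1$ is
integral on $\Lambda'$. By \eqref{eq:basic} and \eqref{eq:Lambda}, the type, the first part and $B_1$ determine $\Lambda'$
in terms of the basis $(v_i)$. Choose a reduced basis $(y_i)$ of $\Lambda'$, with heights $\lambda_i$; then
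$\lambda_i\geq e_i$. Given $B_1$, the form $Q_1$ is determined by the polynomials $cQ_1(y_i)$, which have degree at most
$2\lambda_i+s_0$. Moreover $\sum(2\lambda_i)_+\leq2\hgt\Lambda'+\Delta(e)$. Hence there are at most $q^{X_1+O(s)}$ choices
of $Q_1$, where
\[
X_1=\begin{cases}(n+1)d'+N(e)+\Delta(e)&\text{if $k$ is odd},\\
(n+3)d'+N(e)+\Delta(e)&\text{if $k$ is even}.\end{cases}
\]
By Lemma~\ref{lem:admissible}(c) and Lemma~\ref{lem:cusp} with $\sigma=3s$, the records of the given type have total weight
at most
\begin{equation}\label{eq:type}
q^{X_0+X_1+O(s)}\leq q^{(2n+2)d'-r/2+O(s)} .
\end{equation}

\emph{Step 4: the saving.} Suppose $r\leq d'/(2n)$. Then $e_1\geq d'/(2n)$, so all the degree bounds in Step~3 are at least
$d'/n$. Fix once and for all finitely many polynomials defining the set $Z$ of Theorem~\ref{thm:ode}. The first part
determines the non-degenerate form $Q_0$ in the basis $(v_i)$. By Theorem~\ref{thm:ode}(b), substituting
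$(Q_0,\partial Q_0)$ in one of these polynomials leaves a non-zero polynomial $\Phi(Q_1,\dot Q_1)$. By
Theorem~\ref{thm:ode}(a), every record with this first part satisfies $\Phi(Q_1,\partial Q_1)=0$.

Write $Q_1=\sum_ia_iT_i^2+\sum_{i<j}b_{ij}T_iT_j$, so that $b=(b_{ij})$ describes $B_1$. Regard $\Phi$ as a polynomial in
$(a,\dot a)$, and let $\Phi_0(b,\dot b)$ be a non-zero coefficient. By Lemma~\ref{lem:SZ}, $\Phi_0(b,\partial b)=0$ for a
proportion $\ll q^{-d'/(2n)}$ of the $b$ counted in Step~3. For any other $b$, the polynomial
$\Phi(a,\dot a,b,\partial b)$ in $(a,\dot a)$ is not zero. The vector $(cQ_1(y_i))_i$ is an invertible affine function of
$a$, because squaring all entries of an invertible matrix gives an invertible matrix. So Lemma~\ref{lem:SZ} shows that only
a proportion $\ll q^{-d'/(2n)}$ of the vectors $(cQ_1(y_i))_i$ counted in Step~3 can occur. Thus for these types the bound
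\eqref{eq:type} may be multiplied by a factor $\ll q^{-d'/(2n)}$.

\emph{Step 5: summation.} All heights lie in $\frac12\Z$ and have absolute value at most $d+r$, since
$e_1\leq d'/n\leq e_n$ and $|\omega_a|\leq e_n$. So there are at most $(4d+4r+1)^{2n}$ types with a given integer $r$. The
total weight is therefore
\[
\ll q^{(2n+2)d'+O(s)}\Bigl(q^{-d'/(2n)}\sum_{r\leq d'/(2n)}(d+r)^{2n}q^{-r/2}+\sum_{r>d'/(2n)}(d+r)^{2n}q^{-r/2}\Bigr).
\]
The bracket is $\ll d^{2n}q^{-d'/(4n)}$, and $d-s\leq d'\leq d$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
\begin{proof}
There are fewer than $g$ values of $k$ and at most $q^{O(s)}$ choices of $c$. By Proposition~\ref{prop:count} and
Lemma~\ref{lem:fibre}, the number of good pairs whose curve has an unexpected point of degree less than $g/2$ is
\[
\ll d^{2n}\,q^{(m+1)d+(2n+2)d-d/(4n)+\kappa s},
\]
where $\kappa\geq1$ depends only on $g$. On the other hand $|\cF_d|\geq q^{(m+1)d+(2n+2)d}$, since $h$ has $m+1$
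coefficients and $f$ has $n+1$. Take $s=\lfloor d/(8n\kappa)\rfloor$, which is allowed for large $d$. Together with
Lemma~\ref{lem:good}, this bounds the exceptional proportion by
\[
\ll d^{2n}q^{-d/(8n)}+q^{-d/(24n\kappa)} .
\]
The theorem follows, with $\delta=1/(24n\kappa)$.
\end{proof}

\section{Further remarks}
\begin{enumerate}[leftmargin=*,label=\arabic*.]
\item \emph{The range of degrees.} The inequality $2k<g$ is needed only for the two dimension counts of
\S\ref{sec:ode}, each of which gives codimension at least $g-2k$. For $g/2\leq k<g$ they produce no equation, and another
idea would be required.
\item \emph{Other ground fields.} The proof rests on \eqref{eq:lie}, which is peculiar to characteristic $2$. In other
characteristics a generic pencil has an \'etale automorphism group, and the argument gives nothing. The rationality of $K$
is used in the counting, mainly through Fact~\ref{fact:split}. We have not carried out the count over other global fields
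of characteristic $2$.
\end{enumerate}

\end{document}
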